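# The Graham–Pollak problem for 4-uniform hypergraphs: Alon's lower bound is sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f_r(n)$ be the least number of complete $r$-partite $r$-graphs that partition the complete $r$-graph on $n$ vertices. In 1986 Alon proved $f_4(n)\ge(\frac13-o(1))\binom n2$, and the best known upper bound was $(\frac{11}{12}+o(1))\binom n2$. We prove that $f_4(n)=(\frac13+o(1))\binom n2$. We also show that $(\frac12+o(1))n^2$ products of complete bipartite graphs suffice to partition $E(K_n)\times E(K_n)$. This is optimal and answers a question of Leader, Milićević and Tan. We first solve both problems with subtraction allowed, and then remove the subtraction by a projection argument.

## 1. Introduction

Graham and Pollak [5] proved that $f_2(n)=n-1$. The problem of determining $f_r(n)$ for larger $r$ was posed by Aharoni and Linial (see [1]). Put
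$$c_r=\limsup_{n\to\infty} f_r(n)\Big/\binom{n}{\lfloor r/2\rfloor}.$$
Let $g_d(n)$ be the least number of products of $d$ bicliques (edge sets of complete bipartite graphs) that partition $E(K_n)^d$, and write $g=g_2$.

### Previous results

- Alon [1] proved $f_3(n)=n-2$ and $2/\binom{2d}{d}\le c_r\le1$, where $d=\lfloor r/2\rfloor$. In particular $\frac13\le c_4\le 1$. Cioabă, Kündgen and Verstraëte [4] sharpened the lower bound to $f_4(n)\ge\frac13\binom{n-1}2$.
- Leader, Milićević and Tan [8] proved $\frac12((n-1)^2+1)\le g(n)\le(\frac{14}{15}+o(1))n^2$ and deduced $c_4\le\frac{14}{15}$. They asked whether $g(n)=(\frac45+o(1))n^2$.
- Leader and Tan [9] proved that $c_r\to0$ and that $c_r<1$ for odd $r\ge295$. They singled out the value of $c_4$ as an open problem. Babu and Vishwanathan [3] lowered 295 to 113.
- The best upper bounds to date are due to Babu [2] (July 2026). They are $c_4\le\frac{11}{12}$, $g(n)\le(\frac{11}{12}+o(1))n^2$, $c_r<1$ for odd $r\ge65$, and a bound on $c_r$ of order $r(11/12)^{r/4}\approx r\cdot0.978^r$.

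### New results

**Theorem 1.** $f_4(n)=(\frac13+o(1))\binom n2$. In particular, $c_4=\frac13$.

**Theorem 2.** $g(n)=(\frac12+o(1))n^2$. Moreover, $g_d(n)\le((d+1)2^{-d}+o(1))n^d$ for each fixed $d\ge 2$.

**Corollary 3.**

(a) $c_r\le\frac13$ for every even $r\ge4$, and $c_r<1$ for every odd $r\ge9$.

(b) For $d\ge2$ we have $c_{2d}\le(d+1)2^{-d}$ and $c_{2d+1}\le(2d^2+d+1)2^{-d}$. Hence $c_r=O(r^2\,2^{-r/2})$.

The lower bounds in Theorems 1 and 2 are those quoted above, so we prove only upper bounds. We do not decide whether $c_5<1$ or $c_7<1$.

### The method

Kaski, Koivisto and Korhonen [7] extended Valiant's lemma on "all but one" sums [12] by showing that sums over disjoint sets can be computed almost as cheaply without subtraction as with it. Their idea is to group sets by their projections in a tree, so that work depending only on a projection is done once per projection.

We use projections in a similar spirit to remove subtraction from partitions. Among $m$ sibling leaves of a tree, the sum of all variables but one is
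$$\sum_{u'\ne u}x_{u'}=-x_u+\sum_{u'}x_{u'}.$$
The last sum depends only on the projection of $u$ to its parent. There are $m$ times fewer parents than leaves, so terms containing this sum have negligible total cost. The *set* of siblings of $u$ can therefore stand in for $-x_u$. Using several projections at once, we simulate arbitrary integer coefficients by disjoint sets.

The graphs involved are defined by difference patterns in $[m]^K$, as in the constructions of Razborov [10] and of Huang and Sudakov [6]. Lemma 7 is the observation, also used in [6], that subcubes of patterns have small biclique partitions.

Section 3 gives the identities with subtraction. Section 4 removes the subtraction. Sections 5, 6 and 7 prove Theorem 2, Theorem 1 and Corollary 3, respectively.

## 2. Conventions

For pairwise disjoint sets $A_1,\dots,A_r$, the *box* $[A_1,\dots,A_r]$ is the family of $r$-sets having one element in each $A_i$. It is empty if some $A_i$ is empty. A *biclique* is a box with $r=2$.

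We identify graphs with their edge sets and write $E(Z)$ for the complete graph on $Z$. The least number of bicliques that partition a graph $G$ is $\operatorname{bp}(G)$. A product of families on disjoint ground sets is identified with the family of unions, so a product of boxes is a box.

Fixing the 2nd, 4th, … smallest elements of an $r$-subset of $[n]$ defines a box. These boxes form the *ordered partition*, which shows that $f_r(n)\le\binom n{\lfloor r/2\rfloor}$. By restriction, $f_r$ and $g_d$ are nondecreasing in $n$.

We often use the following fact.

**Projection principle.** Let $G$ be a graph on $Z$ and let $\psi:Z\to Z'$ be a map. Suppose that no edge lies in a fibre of $\psi$, and that adjacency of two vertices depends only on their images. Then $\operatorname{bp}(G)\le|Z'|$.

To see this, partition the image graph into stars and take preimages. In particular, every graph on $Z$ has $\operatorname{bp}\le|Z|$.

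Give each vertex $z$ a variable $x_z$, and write $x(A)=\sum_{a\in A}x_a$. The *edge polynomial* of a graph $G$ is $\sum_{ab\in G}x_ax_b$. We write $e(Z)$ for the edge polynomial of $E(Z)$.

A *piece* on $Z$ is a quadratic form presented as
$$\langle\ell_1,\ell_2,\ell_3\rangle=\ell_1\ell_2+\ell_1\ell_3+\ell_2\ell_3,$$
where the $\ell_\alpha$ are integer linear forms in the variables of $Z$. The piece is *binary* if $\ell_3=0$. It is a *set piece* if $\ell_\alpha=x(A_\alpha)$ for pairwise disjoint sets $A_1,A_2,A_3$. The edge polynomial of $G$ is a sum of $\operatorname{bp}(G)$ binary set pieces.

A *scheme* on disjoint finite sets $Z_1,\dots,Z_d$, with $d\ge2$, is an identity
$$\prod_{i=1}^d e(Z_i)=\sum_{j=1}^N\lambda_j\prod_{i=1}^d q_{ij},\tag{1}$$
where $\lambda_j\in\mathbb Z$, each $q_{ij}$ is a piece on $Z_i$, and $q_{ij}$ is binary whenever $i\ge2$. The scheme is *binary* if the $q_{1j}$ are binary as well. Its *density* is $N/\prod_i|Z_i|$.

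## 3. Identities with subtraction

The form $e(Z)$ is almost negative definite, so it needs $|Z|-1$ binary pieces. A form of balanced signature needs only about half as many. We will use summation by parts to make both factors of $e(X)e(Y)$ balanced.

**Lemma 4.** Let $|Z|=k$ be even, and let $\mathcal A$ be a finite set of nonzero integers. There is an integer quadratic form $\sigma$ on $Z$ such that, for each $\alpha\in\mathcal A$, the form $e(Z)+\alpha\sigma$ is a sum of at most $k/2+2$ binary pieces.

*Proof.* Take $\sigma=C(x_1x_2+x_3x_4+\dots+x_{k-1}x_k)$ for a large integer $C$. Each form $q=e(Z)+\alpha\sigma$ is then nondegenerate of signature $(k/2,k/2)$.

Meyer's theorem [11, Ch. IV, §3.2] states that a nondegenerate indefinite rational quadratic form in at least five variables has a nontrivial rational zero. Such a zero lets us split off a hyperbolic plane, and the orthogonal complement again has balanced signature. Repeating this, we find that $q$ vanishes identically on a rational subspace of codimension $c\le k/2+2$.

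The integer points of this subspace form a direct summand of $\mathbb Z^k$. After a unimodular change of variables, the subspace is therefore $z_1=\dots=z_c=0$. Every monomial of $q$ then contains one of $z_1,\dots,z_c$. Hence $q=\sum_{i\le c}z_i\ell_i$ with integer linear forms $\ell_i$. ∎

**Lemma 5.** Let $X,X'$ be disjoint sets of size $h$, where $6\mid h$. Then $e(X)-2e(X')$ is a sum of at most $h+2$ binary pieces. It is also a sum, with signs, of at most $2h/3+2$ pieces.

*Proof.* Put $\nu=h/2$. Name the variables of $X$ as $x_1,\dots,x_h$, and those of $X'$ as $z_1,\dots,z_\nu,z'_1,\dots,z'_\nu$. Put
$$\tau_j=x_{2j-1}+x_{2j}+2z_j,\qquad w_j=2z_j+\sum_{i>j}\tau_i,\qquad \zeta=\sum_j z_j .$$
Then
$$(x_{2j-1}+w_j)(x_{2j}+w_j)-(w_j-z_j)^2=x_{2j-1}x_{2j}+\tau_jw_j-z_j^2 .$$
Summed over $j$, the right side is $3\sum_j z_j^2$ plus the second elementary symmetric polynomial of $x_1,\dots,x_h,2z_1,\dots,2z_\nu$. This equals
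$$e(X)+\sum_jz_j^2+2\zeta\,(x(X)+\zeta).$$
Since $-2e(X')=\sum_j z_j^2+\sum_j (z_j')^2-x(X')^2$, we obtain
$$
\begin{aligned}
e(X)-2e(X')={}&\sum_{j=1}^\nu(x_{2j-1}+w_j)(x_{2j}+w_j)-2\zeta\,(x(X)+\zeta)-x(X')^2\\
&+\sum_{j=1}^\nu (z_j')^2-\sum_{j=1}^\nu(w_j-z_j)^2 .
\end{aligned}
$$

The first line consists of $\nu+2$ products of two integer linear forms. A difference of two squares is also such a product. Pairing all the squares in the second line proves the first claim.

For the second claim, form only $\nu/3$ such pairs. This leaves $4\nu/3+2$ products and $4\nu/3$ signed squares. Attach each square to a different product, using
$$uv-z^2=\langle u-z,\;v-z,\;z\rangle,\qquad uv+z^2=-\langle -u-z,\;v-z,\;z\rangle .$$
The result has $4\nu/3+2=2h/3+2$ pieces. ∎

**Proposition 6.** For every $\varepsilon>0$ there are schemes of each of the following kinds, with all $|Z_i|\ge1/\varepsilon$:

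(a) a scheme with $d=2$ and density at most $\frac13+\varepsilon$;

(b) a binary scheme with $d=2$ and density at most $\frac12+\varepsilon$;

(c) for any given $d\ge2$, a binary scheme with density at most $(d+1)2^{-d}+\varepsilon$.

*Proof.* For (a) and (b), let $X$ be the disjoint union of sets $X_1,\dots,X_L$ of size $h$, where $6\mid h$. Let $|Y|=k$ be even. Put $t_i=e(X_i)$ and $t=e(Y)$. By the projection principle, $\rho=e(X)-\sum_it_i$ is a sum of at most $L$ binary pieces.

By Lemma 4 with $\mathcal A=\{-1,-2,-4,\dots,-2^L\}$, there is a form $\sigma$ on $Y$ such that each of
$$b_i=2^{L+1-i}\sigma-t\qquad(1\le i\le L+1)$$
is a sum of at most $k/2+2$ binary pieces. We have $t=b_i-2b_{i+1}$ for $1\le i\le L$. Summation by parts gives
$$e(X)e(Y)=\rho t+t_1b_1-2t_Lb_{L+1}+\sum_{i=2}^L(t_i-2t_{i-1})\,b_i .$$
Expand this using Lemma 5. We get a scheme with
$$N\le Lk+\bigl(2h+L(\theta h+2)\bigr)(k/2+2),$$
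where $\theta=2/3$ in case (a) and $\theta=1$ in case (b). As $L=h=k\to\infty$, the density $N/(Lhk)$ is at most $\theta/2+o(1)$.

For (c), choose distinct positive integers $\alpha_0,\dots,\alpha_d$ such that $\alpha_j-\alpha_l$ divides $\alpha_j$ whenever $j\ne l$. Such sets exist by a standard induction: if $\mathcal A$ has this property and $a$ is the product of its elements, then $\{a\}\cup(a+\mathcal A)$ has it too.

Take sets $Z_1,\dots,Z_d$ of even size $k$, with forms $\sigma_i$ given by Lemma 4 for these integers. The polynomial $F(\alpha)=\prod_i(e(Z_i)+\alpha\sigma_i)$ has degree at most $d$ in $\alpha$. Lagrange interpolation gives
$$\prod_ie(Z_i)=F(0)=\sum_{l=0}^d\Bigl(\prod_{j\ne l}\frac{\alpha_j}{\alpha_j-\alpha_l}\Bigr)F(\alpha_l).$$
The coefficients are integers, so this yields a binary scheme with $N\le(d+1)(k/2+2)^d$. Take $k$ large. ∎

## 4. Removing subtraction by projection

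Let $U=[m]^K$ with $m\ge 2$. We always fix $K$ first and then let $m\to\infty$. Implied constants in this section may depend on everything except $m$, so $O(m^{K-1})=o(|U|)$.

A *pattern* is a subset $\pi\subseteq[K]$, regarded as a vertex of the cube graph $Q_K$. The *signed size* of a family $\Pi$ of patterns is $\sum_{\pi\in\Pi}(-1)^{|\pi|}$. For $u,u'\in U$, let $\Delta(u,u')$ be the set of coordinates in which they differ.

Given a finite set $Z$, put $Z^*=U\times Z$. An edge $\{(u,a),(u',b)\}$ of $E(Z^*)$ has *pattern* $\Delta(u,u')$ and *label* $\{a,b\}$, where $a=b$ is allowed. Let $G_\pi(a,b)$ be the graph of all edges with pattern $\pi$ and label $\{a,b\}$.

Call $(\pi,\{a,b\})$ *admissible* if $a\ne b$ or $\pi\ne\emptyset$. The graphs $G_\pi(a,b)$ with admissible indices are nonempty, and they partition $E(Z^*)$.

**Lemma 7.** If $(\pi,\{a,b\})$ is admissible and $i\notin\pi$, then
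$$\operatorname{bp}\bigl(G_\pi(a,b)\cup G_{\pi\cup\{i\}}(a,b)\bigr)\le2m^{K-1}.$$

*Proof.* Project $U\times\{a,b\}$ by deleting the $i$th coordinate of $U$. Adjacency in the union depends only on the images. By admissibility, no edge lies in a fibre. Apply the projection principle. ∎

Thus adjacent patterns, which have opposite signs, cancel at negligible cost. We use this first for the coefficients inside the pieces, and then for the weights $\lambda_j$.

### 4.1 From linear forms to sets

**Lemma 8.** Suppose that a scheme on $Z_1,\dots,Z_d$ has density $\delta$. Let $i\in[d]$ and $\varepsilon>0$. There is a scheme of density at most $\delta+1/|Z_i|+\varepsilon$ in which $Z_i$ is replaced by a larger set $Z_i^*$, the other sets are unchanged, and the following hold.

1. All pieces on $Z_i^*$ are set pieces $\langle x(A_1),x(A_2),x(A_3)\rangle$. The boxes $[A_1,A_2,A_3]$ belonging to different terms of the scheme are disjoint.
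2. If the old scheme is binary, so is the new one.
3. If $i'\ne i$ and all old pieces on $Z_{i'}$ are set pieces, then so are all new pieces on $Z_{i'}$.

*Proof.* Put $Z=Z_i$, and write the scheme as
$$e(Z)F=\sum_{j=1}^N\langle\ell_{j1},\ell_{j2},\ell_{j3}\rangle F_j,\tag{2}$$
where $F=\prod_{i'\ne i}e(Z_{i'})$ and $F_j=\lambda_j\prod_{i'\ne i}q_{i'j}$.

*The sets.* Take $K\ge2$ large, and choose large pairwise disjoint sets of coordinates $C_{j\alpha}\subseteq[K]$ for $j\in[N]$ and $\alpha\in[3]$. For each $a\in Z$, choose a family $\Pi_{j\alpha}(a)$ of nonempty subsets of $C_{j\alpha}$ whose signed size is the coefficient of $x_a$ in $\ell_{j\alpha}$. Use the empty family when that coefficient is zero. For $u\in U$ put
$$A_{j\alpha}(u)=\{(u',a)\in Z^*:\Delta(u,u')\in\Pi_{j\alpha}(a)\}.$$
For fixed $j$ and $u$, these three sets are pairwise disjoint. If $\ell_{j3}=0$, the third is empty.

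Consider a triple in $[A_{j1}(u),A_{j2}(u),A_{j3}(u)]$. In each coordinate, at least two of its three vertices agree with $u$. Hence the triple determines $u$. The difference pattern between $u$ and any vertex of the triple is a nonempty subset of some $C_{j\alpha}$, so the triple also determines $j$. These boxes are therefore disjoint for distinct pairs $(j,u)$.

*The identity.* For admissible $(\pi,\{a,b\})$ put
$$M_\pi(a,b)=\sum_{(u,u'):\,\Delta(u,u')=\pi}x_{(u,a)}\,x_{(u',b)} .$$
This is the edge polynomial of $G_\pi(a,b)$ if $a\ne b$, and twice that polynomial if $a=b$. These polynomials have disjoint supports, so they form a basis of a free abelian group $\mathcal M$. Define an additive map $\phi$ on $\mathcal M$ by
$$\phi(M_\pi(a,b))=(-1)^{|\pi|}x_ax_b .$$

Let $\pi,\pi'$ be disjoint patterns, and let $u',u''\in U$. If $\Delta(u',u'')=\pi\cup\pi'$, there is exactly one $u$ with $\Delta(u,u')=\pi$ and $\Delta(u,u'')=\pi'$. Otherwise there is none. Consequently, for $\alpha\neq\beta$,
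$$\sum_{u\in U}x(A_{j\alpha}(u))\,x(A_{j\beta}(u))=\sum_{a,b\in Z}\ \sum_{\pi\in\Pi_{j\alpha}(a)}\ \sum_{\pi'\in\Pi_{j\beta}(b)}M_{\pi\cup\pi'}(a,b).$$
This lies in $\mathcal M$, and $\phi$ maps it to $\ell_{j\alpha}\ell_{j\beta}$. Now put
$$S_j=\sum_{u\in U}\bigl\langle x(A_{j1}(u)),x(A_{j2}(u)),x(A_{j3}(u))\bigr\rangle,\qquad S_0=\sum_{u\in U}e(\{u\}\times Z).$$
These lie in $\mathcal M$, with $\phi(S_j)=\langle\ell_{j1},\ell_{j2},\ell_{j3}\rangle$ and $\phi(S_0)=e(Z)$. The new scheme comes from the identity
$$e(Z^*)F=\sum_{j=1}^NS_jF_j+(e(Z^*)-S_0)F+D,\qquad D:=S_0F-\sum_{j=1}^NS_jF_j .\tag{3}$$

*The count.* The first sum in (3) contributes $N|U|$ terms. Projecting $Z^*$ to $U$ shows that $e(Z^*)-S_0$ is a sum of at most $|U|$ binary set pieces. So the second summand contributes at most $|U|\prod_{i'\ne i}|Z_{i'}|$ terms, all made of binary set pieces.

Write $D=\sum_\mu D_\mu\,\mu$, where $\mu$ runs over the monomials occurring in $F$ or in some $F_j$. By (2), each $D_\mu$ lies in $\ker\phi$.

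For a fixed label, the admissible patterns induce $Q_K$ or $Q_K-\{\emptyset\}$, and both graphs are connected. It follows that $\ker\phi$ is generated over $\mathbb Z$ by the elements
$$M_\pi(a,b)+M_{\pi\cup\{l\}}(a,b),\qquad (\pi,\{a,b\})\text{ admissible},\quad l\notin\pi .$$
There are $O(1)$ such generators. By Lemma 7, each is an integer combination of $O(m^{K-1})$ binary set pieces.

There are also only $O(1)$ monomials $\mu$. Each is a product of one binary piece $x_cx_{c'}$ on each $Z_{i'}$ with $i'\ne i$. If all old pieces on $Z_{i'}$ are set pieces, then $c\ne c'$, so $x_cx_{c'}$ is a set piece too.

Thus $D$ contributes $O(m^{K-1})$ terms, and the density is at most $\delta+1/|Z|+O(1/m)$. All terms outside the first sum in (3) use only binary pieces, so their boxes $[A_1,A_2,\emptyset]$ are empty. Properties 1–3 follow. ∎

### 4.2 From weights to disjoint bicliques

We need a standard matching property of the cube.

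**Lemma 9.** Let $K\ge2$. Delete from $Q_K$ a family of fewer than $K$ patterns with signed size $0$. The remaining graph has a perfect matching.

*Proof.* Suppose that $p$ even and $p$ odd patterns are deleted. Call the edges in direction 1 *rungs*. Contracting the rungs gives $Q_{K-1}$, which is $(K-1)$-connected.

By Menger's theorem, there are $p$ vertex-disjoint paths in $Q_{K-1}$ from the $p$ rungs whose even end is deleted to the $p$ rungs whose odd end is deleted. A rung with both ends deleted is a path by itself. Along each path, match the odd end of each rung except the last to the even end of the next rung. Complete the matching with the rungs that lie on no path. ∎

**Lemma 10.** Let $J$ be finite. For each $j\in J$, let $V_j,W_j$ be disjoint subsets of $Z$, and let $\lambda_j\in\mathbb Z$. Put $K=2+\sum_j|\lambda_j|$. There are sets $W_j(u)\subseteq U\times W_j$, for $j\in J$ and $u\in U$, and a graph $R$ on $Z^*$ with $\operatorname{bp}(R)\le|U|$, such that the following hold for the bicliques
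$$H_j(u)=[\{u\}\times V_j,\;W_j(u)].$$

1. For each $u$, the sets $W_j(u)$, $j\in J$, are pairwise disjoint. The graph $R$ and all the bicliques $H_j(u)$ are pairwise edge-disjoint.
2. Suppose that $I\subseteq J$ satisfies $\sum_{j\in I}\lambda_jx(V_j)x(W_j)=e(Z)$. Then the graph
$$L_I=E(Z^*)\setminus\Bigl(R\cup\bigcup_{j\in I,\,u\in U}H_j(u)\Bigr)$$
has $\operatorname{bp}(L_I)=O(m^{K-1})$.

*Proof.* Let $R$ consist of all edges with pattern $\{1\}$. Projecting to $U$ gives $\operatorname{bp}(R)\le|U|$.

There are $2^{K-1}\ge K$ patterns of each parity. So we can choose pairwise disjoint families $\Pi_j$, none having $\{1\}$ as a member, such that $\Pi_j$ has $|\lambda_j|$ members and signed size $\lambda_j$. Put
$$W_j(u)=\{u'\in U:\Delta(u,u')\in\Pi_j\}\times W_j .$$
Since $V_j\cap W_j=\emptyset$, the bicliques $H_j(u)$, $u\in U$, partition the edges with label in $[V_j,W_j]$ and pattern in $\Pi_j$. This proves 1.

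For 2, we treat each label separately. For a label $\{a,b\}$ with $a\ne b$, the removed patterns are $\{1\}$ and the members of those $\Pi_j$ with $j\in I$ and $\{a,b\}\in[V_j,W_j]$. There are fewer than $K$ of them. Comparing coefficients of $x_ax_b$ in the hypothesis shows that their signed size is $-1+1=0$. By Lemma 9, the remaining patterns split into adjacent pairs.

For a label $\{a,a\}$, the remaining admissible patterns are all those other than $\emptyset$ and $\{1\}$. They split into adjacent pairs in direction 1.

Thus $L_I$ is a disjoint union of $O(1)$ graphs of the kind in Lemma 7. ∎

## 5. Proof of Theorem 2

Let $\gamma=\frac12$ and $d=2$, or let $\gamma=(d+1)2^{-d}$ with $d\ge 2$ arbitrary. Fix $\varepsilon>0$.

Take a binary scheme from Proposition 6 and apply Lemma 8 to each factor in turn, using a sufficiently small error parameter throughout. We obtain a scheme (1) of density at most $\gamma+\varepsilon$, with all $|Z_i|\ge1/\varepsilon$, in which every piece is a binary set piece.

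Write $q_{dj}=x(V_j)x(W_j)$. Put $\mathcal E=E(Z_1)\times\dots\times E(Z_{d-1})$, and let $\Gamma_j\subseteq\mathcal E$ be the product of the bicliques given by $q_{1j},\dots,q_{d-1,j}$. For $f\in\mathcal E$, put $I(f)=\{j:f\in\Gamma_j\}$. Taking the coefficient of the monomial of $f$ in (1) gives
$$\sum_{j\in I(f)}\lambda_jx(V_j)x(W_j)=e(Z_d).$$

Apply Lemma 10 with $Z=Z_d$. The families
$$\Gamma_j\times H_j(u)\quad(j\in[N],\ u\in U),\qquad \mathcal E\times R,\qquad \{f\}\times L_{I(f)}\quad(f\in\mathcal E)$$
partition $\mathcal E\times E(Z_d^*)$, as one sees by fixing $f$. They split into at most
$$N|U|+|U|\prod_{i<d}|Z_i|+O(m^{K-1})$$
products of bicliques. Fix a large $m$ and rename $Z_d^*$ as $Z_d$. We have partitioned $\prod_iE(Z_i)$ into at most $(\gamma+3\varepsilon)\prod_i|Z_i|$ products of bicliques.

Now let $n$ be divisible by every $|Z_i|$. Split the vertices of the $i$th copy of $K_n$ into groups of size $|Z_i|$. The tuples in $E(K_n)^d$ all of whose edges lie inside groups need at most $(\gamma+3\varepsilon)n^d$ products.

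In each copy of $K_n$, the edges between groups form a graph with $\operatorname{bp}\le\varepsilon n$. Classify the remaining tuples by the first position that holds such an edge. Each class is a product of graphs and needs at most $\varepsilon n^d$ products. Hence
$$g_d(n)\le(\gamma+(d+3)\varepsilon)n^d .$$
Monotonicity in $n$ completes the proof. ∎

## 6. Proof of Theorem 1

The reduction from $f_4$ to $g$ in [8] now gives only $c_4\le\frac12$. To reach $\frac13$ we use boxes whose parts meet both factors of $E(X)\times E(Y)$. Such boxes also contain 4-sets that do not split as $2+2$, and we must keep these from being covered twice.

**Lemma 11.** For every $\varepsilon>0$ there are disjoint sets $X,Y$, each of size at least $1/\varepsilon$, and at most $(\frac13+\varepsilon)|X||Y|$ pairwise disjoint boxes of 4-subsets of $X\cup Y$, such that the boxes cover $E(X)\times E(Y)$ and contain no 4-subset of $X$.

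*Proof.* Take a scheme from Proposition 6(a), and apply Lemma 8 first to $Z_2$ and then to $Z_1$. With sufficiently small error parameters, this gives an identity
$$e(X)e(Z)=\sum_{j=1}^N\lambda_j\,\bigl\langle x(A_{j1}),x(A_{j2}),x(A_{j3})\bigr\rangle\,x(V_j)x(W_j)\tag{4}$$
in set pieces, with $|X|,|Z|\ge3/\varepsilon$ and density at most $\frac13+\frac\varepsilon3$. The boxes $[A_{j1},A_{j2},A_{j3}]$ are pairwise disjoint.

Apply Lemma 10 with index set $[N]\times[3]$, giving the index $(j,\alpha)$ the data $V_j,W_j,\lambda_j$. Put $Y=Z^*$. For $j\in[N]$ and $u\in U$, define
$$\mathcal B_j(u)=\bigl[A_{j1}\cup W_{j1}(u),\ \ A_{j2}\cup W_{j2}(u),\ \ A_{j3}\cup W_{j3}(u),\ \ \{u\}\times V_j\bigr].$$
The four parts are pairwise disjoint. The fourth lies in $Y$, so no member of the box lies inside $X$.

*The boxes $\mathcal B_j(u)$ are pairwise disjoint.* Let $T\in\mathcal B_j(u)\cap\mathcal B_{j'}(u')$. Let $v$ and $v'$ be the elements of $T$ in the fourth parts of the two boxes.

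If $|T\cap Y|=1$, then $v=v'$, so $u=u'$. Also $T\cap X$ lies in both $[A_{j1},A_{j2},A_{j3}]$ and $[A_{j'1},A_{j'2},A_{j'3}]$, so $j=j'$.

If $|T\cap Y|\ge2$, choose a 2-subset of $T\cap Y$ containing $v$ and $v'$. It is an edge of some $H_{j\alpha}(u)$ and of some $H_{j'\alpha'}(u')$. By Lemma 10, $(j,u)=(j',u')$.

*Completing the cover.* The members of $\mathcal B_j(u)$ with exactly two elements in $X$ form the family
$$\bigl([A_{j2},A_{j3}]\times H_{j1}(u)\bigr)\ \cup\ \bigl([A_{j1},A_{j3}]\times H_{j2}(u)\bigr)\ \cup\ \bigl([A_{j1},A_{j2}]\times H_{j3}(u)\bigr).$$
For $f\in E(X)$, let $I(f)$ be the set of pairs $(j,\alpha)$ such that $f$ joins the two sets $A_{j\beta}$ with $\beta\ne\alpha$. Taking the coefficient of the monomial of $f$ in (4) gives
$$\sum_{(j,\alpha)\in I(f)}\lambda_jx(V_j)x(W_j)=e(Z).$$

The part of $E(X)\times E(Y)$ not yet covered is therefore the disjoint union of $E(X)\times R$ and the families $\{f\}\times L_{I(f)}$. By Lemma 10, it splits into at most $|X||U|+O(m^{K-1})$ boxes. The total number of boxes is at most
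$$N|U|+|X||U|+O(m^{K-1}),$$
which is at most $(\frac13+\varepsilon)|X||Y|$ for large $m$. ∎

*Proof of Theorem 1.* Fix $0<\varepsilon<\frac12$. Fix sets $X,Y$ and a family of boxes as in Lemma 11, and call this family the *gadget*. Implied constants may now depend on $\varepsilon$.

For large $n$, choose a prime $p$ with $n^{1/3}\le p\le3n^{1/3}$. We may assume $p\ge|Y|$, and we regard $Y$ as a subset of $\mathbb F_p$. Put $s=p|Y|$ and $B=\lceil n/s\rceil$. By monotonicity it suffices to treat $Bs=n+O(n^{1/3})$ vertices. Divide them into $B$ linearly ordered *blocks* of size $s$, and identify each block with $Y\times\mathbb F_p$.

*Placing the gadgets.* In each block choose $\lfloor s/|X|\rfloor$ disjoint sets of size $|X|$, called *cells*. There are at most $Bs/2\le n\le p^3$ cells in all. We can therefore assign to the cells $C$ distinct polynomials $F_C\in\mathbb F_p[y]$ of degree at most 3 with constant term zero.

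For a cell $C$, a block $P'$ later than the block of $C$, and $c\in\mathbb F_p$, put
$$Y(C,P',c)=\{(y,F_C(y)+c):y\in Y\}\subseteq P'.$$
For fixed $C$ and $P'$, these $p$ sets partition $P'$. Place a copy of the gadget on each set $C\cup Y(C,P',c)$, with $C$ in the role of $X$. The number of boxes used is at most
$$\binom B2\cdot\frac s{|X|}\cdot p\cdot\Bigl(\frac13+\varepsilon\Bigr)|X||Y|=\Bigl(\frac13+\varepsilon\Bigr)s^2\binom B2 .$$

*No 4-set is covered twice.* Let $T$ be covered by the copy indexed by $(C,P',c)$. By Lemma 11, $T$ meets $P'$.

If $T$ meets two blocks, then the later one is $P'$. Any element of $T$ in the earlier block determines $C$, and any element in $P'$ then determines $c$.

If $T$ lies in one block, then that block is $P'$, and $T$ consists of four points on the graph of $F_C+c$. Four points determine a polynomial of degree at most 3, so they determine $C$ and $c$.

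In both cases $T$ determines the copy. Within one copy, the boxes are disjoint.

*The uncovered 4-sets.* We classify these by their projection to the set of blocks.

- **At least three elements in one block.** Assign to each such uncovered set one of its triples that lies in a block. The sets assigned to a given triple form a box with three singleton parts. This uses at most $Bs^3$ boxes.

- **Two elements in each of two blocks $P<P'$.** Such a set is covered exactly when its pair in $P$ lies in a cell $C$ and its pair in $P'$ lies in some $Y(C,P',c)$. By the projection principle, the pairs of $P$ lying in no cell form a graph with $\operatorname{bp}\le s/|X|+|X|$. For each cell $C$, the pairs of $P'$ lying in no $Y(C,P',c)$ form a graph with $\operatorname{bp}\le p$. So each pair of blocks needs at most
$$\Bigl(\frac s{|X|}+|X|\Bigr)s+\frac s{|X|}\cdot|X|\cdot p\ \le\ 2\varepsilon s^2+|X|s$$
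further boxes.

- **Two elements in a block $P$ and one in each of two other blocks.** None of these is covered. For each $P$ they form the product of $E(P)$ with a complete $(B-1)$-partite graph. This uses at most $sB^2$ boxes in all.

- **Four different blocks.** None of these is covered. Take preimages of the ordered partition of the 4-sets of blocks. This uses at most $B^2$ boxes.

Since $s=\Theta(n^{1/3})$ and $B=\Theta(n^{2/3})$, we conclude that
$$f_4(n)\le\Bigl(\frac13+3\varepsilon\Bigr)s^2\binom B2+O(Bs^3+sB^2)=\Bigl(\frac13+3\varepsilon\Bigr)\binom n2+O(n^{5/3}).$$
As $\varepsilon$ is arbitrary, this matches the lower bound $f_4(n)\ge\frac13\binom{n-1}2$ of [4]. ∎

## 7. Proof of Corollary 3

**(a)** As in [8], classifying sets by their second smallest element gives $f_{r+2}(n)\le\sum_{i<n}f_r(i)$, and hence $c_{r+2}\le c_r$. By Theorem 1, $c_r\le\frac13$ for every even $r\ge4$.

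Now let $r=2d+1$ with $d\ge4$, and consider the ordered partition of the $r$-subsets of $[2n]$. Its boxes, some of them empty, are indexed by the $d$-subsets of $[2n]$. There are $\binom n2\binom n{d-2}$ indices with exactly two elements in $[n]$. Their boxes cover precisely the $r$-sets with four or five elements in $[n]$.

Since $2d-4\ge4$, these $r$-sets can instead be partitioned into
$$f_4(n)f_{2d-3}(n)+f_5(n)f_{2d-4}(n)\le\Bigl(\frac23+o(1)\Bigr)\binom n2\binom n{d-2}$$
boxes. Therefore $c_r\le1-\frac13\binom d22^{-d}<1$.

**(b)** We use the block argument of Leader and Tan [9]. Let $d=\lfloor r/2\rfloor$, and take $B$ blocks of size $s$. Classify the $r$-sets by their intersection sizes $r_1,\dots,r_B$ with the blocks. A product of ordered partitions splits each class into at most $s^{\sum_i\lfloor r_i/2\rfloor}$ boxes.

The classes with $\sum_i\lfloor r_i/2\rfloor<d$ need $O_{B,r}(s^{d-1})$ boxes in total. In every other class, at most one $r_i$ is odd.

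Call a block *heavy* if $r_i\ge2$. Merge classes that differ only in the position of the block with $r_i=1$. A merged class is handled by partitioning its restriction to the heavy blocks, and adding the union of the other blocks as one more part. After merging, there are $O_r(B^{d-1})$ classes with fewer than $d$ heavy blocks, and each needs at most $s^d$ boxes.

For each choice of $d$ heavy blocks, there is one class with two elements in each of them. It needs at most $g_d(s)$ boxes. If $r$ is odd, there are also $d$ classes with three elements in one heavy block, and each needs at most $s\,g_{d-1}(s)$ boxes.

Apply Theorem 2, together with $g_1(s)\le s$. Letting $s\to\infty$ and then $B\to\infty$ gives
$$c_{2d}\le\frac{d+1}{2^d},\qquad c_{2d+1}\le\frac{d+1}{2^d}+d\cdot\frac d{2^{d-1}}=\frac{2d^2+d+1}{2^d}.\qquad∎$$
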